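\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\ev}{\mathsf e}
\newcommand{\T}{{\sf T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Rayleigh-Taylor overturning]
{Overturning from arbitrarily small data for the two-phase Navier-Stokes equations with surface tension and gravity}
\author{Claude}
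\date{Autonomous unpublished manuscript}

\begin{abstract}
Two viscous incompressible fluids fill $\R^{n+1}$, with the heavier one on top. We show that the Rayleigh-Taylor instability can turn the interface over, starting from arbitrarily small disturbances. In every dimension, for all densities and viscosities, and for sufficiently small surface tension, we construct a classical solution which leaves the flat equilibrium at $t=-\infty$ and whose normal turns through any prescribed angle. In particular, there are arbitrarily small initial data for which the gradient of the height function blows up in finite time, although the interface remains real analytic.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let two immiscible fluids occupy the regions $\Omega_1(t)$ and $\Omega_2(t)$ of $\R^{n+1}$, below and above an interface $\Gamma(t)$, and let $\Omega(t)=\Omega_1(t)\cup\Omega_2(t)$. We write points as $(x,y)\in\R^n\times\R$. The vertical unit vector is $\ev$, and $v_\ev$ is the vertical component of a vector $v$. The velocity $u$ and the modified pressure $q$ satisfy
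\begin{equation}\label{NS}
\left\{
\begin{aligned}
\rho\big(\partial_tu+(u|\nabla)u\big)-\mu\Delta u+\nabla q&=0&&\text{in }\Omega(t),\\
\dv u&=0&&\text{in }\Omega(t),\\
-\jump{S(u,q)\nu}&=\big(\sigma\kappa+\jump{\rho}\gamma_ay\big)\nu&&\text{on }\Gamma(t),\\
\jump{u}=0,\qquad V&=(u|\nu)&&\text{on }\Gamma(t).
\end{aligned}\right.
\end{equation}
The density $\rho$ and the viscosity $\mu$ take the positive constant values $\rho_i,\mu_i$ in $\Omega_i(t)$, and $S(u,q)=\mu(\nabla u+(\nabla u)^\T)-qI$. The unit normal $\nu$ points into $\Omega_2(t)$, $V$ is the normal velocity, and $\jump{\cdot}$ is the upper trace minus the lower one. The mean curvature $\kappa$ is normalized by $\kappa\nu=\Delta_\Gamma\,\mathrm{id}$. The constants $\sigma\ge0$ and $\gamma_a>0$ are the surface tension and the acceleration of gravity. We always assume $\rho_2>\rho_1$.

Pr\"uss and Simonett \cite[Theorem 1.1]{PS1} proved the following for $\sigma>0$ and $p>n+3$. Let $\Gamma(0)$ be the graph of $h_0$, let
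\begin{equation}\label{phase}
(u_0,h_0)\in W^{2-2/p}_p(\Omega(0),\R^{n+1})\times W^{3-2/p}_p(\R^n)
\end{equation}
satisfy the natural compatibility conditions, and let $\|\nabla h_0\|_\infty$ be small in terms of $\|u_0\|_\infty$. Then \eqref{NS} has a local solution, which is unique in a class of maximal $L_p$-regularity, and $\Gamma(t)$ is the graph of a real analytic function $h(t,x)$ for $t>0$. In \cite{PS3} they showed that the equilibrium $(u,h)=(0,0)$ is unstable.

These results leave open what the instability does to the interface. Experiments show that it overturns and rolls up, but an instability theorem only follows a solution until it leaves some small ball. Our main result follows a solution from the equilibrium through any number of turns.

\begin{thm}\label{th:main}
Let $n\ge1$, $\rho_2>\rho_1>0$ and $\mu_1,\mu_2,\gamma_a>0$. Given $\Theta>0$ and $\delta>0$, there is $\sigma_*>0$ such that for every $\sigma\in[0,\sigma_*]$ problem \eqref{NS} has a classical solution $(u,q,\Gamma)$ on $(-\infty,0)$ with the following properties.
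\begin{itemize}
\item[(a)] $\Gamma(t)$ is an embedded, real analytic copy of $\R^n$ which is asymptotic to $\{y=0\}$ and depends analytically on $t$. Moreover, $u(t)\in W^2_p(\Omega(t))$ for $2\le p<\infty$.
\item[(b)] For all sufficiently negative $t$ the interface is the graph of a function $h(t)$, and there is $\omega>0$ such that
\[
\|u(t)\|_{W^2_p(\Omega(t))}+\|h(t)\|_{W^m_p(\R^n)}\le C_{m,p}\,e^{\omega t},\qquad m\in\mathbb N,\quad 2\le p<\infty .
\]
\item[(c)] There are a particle path $P(t)\in\Gamma(t)$ and an increasing bijection $\vartheta:(-\infty,0)\to(0,\Theta)$ such that
\[
\big|\nu(t,P(t))-\big(\cos\vartheta(t)\,\ev-\sin\vartheta(t)\,e_1\big)\big|\le\delta,\qquad t<0 .
\]
\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
Let $n,\rho_i,\mu_i,\gamma_a$ be as above, and let $\sigma>0$ be sufficiently small. Then for each $p>n+3$, every neighborhood of zero in the space \eqref{phase} contains compatible data with the following property. The height function of the local solution from \cite{PS1} extends analytically to $(0,t_*)\times\R^n$ for some $t_*<\infty$, and
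\[
\lim_{t\to t_*-}\|\nabla h(t)\|_\infty=\infty .
\]
The solution continues classically beyond $t_*$, and at a later time $\Gamma(t)$ is not a graph.
\end{cor}

\begin{rems}\label{rem:main}
(a) The surface tension is fixed before the size of the data is chosen. The only smallness condition in the proof is that the Morton number
\[
\mathrm{Mo}:=\jump{\rho}\gamma_a(\mu_1+\mu_2)^4/(\rho_2^2\sigma^3)
\]
exceed a constant depending on $n$, $\Theta$, $\delta$, $\rho_1/\rho_2$ and $\mu_1/\mu_2$. Hence the theorem also applies to any given $\sigma$ if the fluids are viscous enough.
\smallskip\\
(b) For $n=1$ and $\delta<1$ the interface is a spiral around $P(t)$. Indeed, consider the direction of the chord from $P(t)$ to a point on the right half of $\Gamma(t)$. It is continuous in time and in the second point. It tends to the tangent at one end and to $e_1$ at the other, and it tends uniformly to $e_1$ as $t\to-\infty$. By (c) it turns through an angle of at least $\vartheta(t)-\pi/2$ along the curve. So a vertical line can meet the interface as often as we wish.
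\smallskip\\
(c) The theorem does not cover small Morton numbers, and the threshold obtained here is far from realistic values. The data are specially prepared, and the overturning takes place on a scale much smaller than the longest wave present. We make no claim about generic data.
\end{rems}

The linear theory of the Rayleigh-Taylor instability is classical \cite{Ch}. Nonlinear instability was proved by Hwang and Guo \cite{HG} for inviscid fluids with smooth density. For sharp interfaces between viscous fluids it was proved in \cite{PS3}, by Wang and Tice \cite{WT} for periodic layers, and by Wilke \cite{Wi} for cylinders. In all these works the interface, or the density, stays close to equilibrium.

Turning of graphs is known for the Muskat problem and for water waves from the work of Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL}. Self-intersection of a one-phase viscous free surface was established in \cite{CCFGG,CS}. These constructions start far from equilibrium. The work closest to ours concerns the gravity Stokes flow, without inertia and surface tension, whose long-time and unstable behavior is studied by Gancedo, Granero-Belinch\'on and Salguero \cite{GGS}, and by these authors with Hu and Yao \cite{GGHSY}. We know of no earlier proof of overturning from arbitrarily small data for a viscous interface.

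The proof rests on two properties of a viscous Rayleigh-Taylor mode of wave number $k$, in the range where inertia and capillarity are negligible. Its growth rate is proportional to $1/k$, and its velocity gradient on the interface is skew-symmetric. Thus a long wave grows much faster than a short one, and it rotates the short one without straining it. We superpose $N$ waves of widely separated lengths, each with final slope $\Theta/N$. Their rotations add up to $\Theta$, while the quadratic errors add up to $O(1/N)$.

That a deformation can combine small strain with large rotation goes back to John \cite{Jo}, and the superposition is reminiscent of Nash's corrugations \cite{Na}. Our function spaces are relatives of the exponentially weighted Wiener algebras of Duchon and Robert \cite{DR}. The main difficulty is that the approximate solution is not small in these spaces. We invert its linearization by rotating each frequency band with the longer waves, in the spirit of Bony's paraproducts \cite{Bo}. What remains is either small or triangular with respect to the bands.

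Section 2 contains the Lagrangian form of the problem and the function spaces. In Section 3 we solve the problem linearized at the flat interface. In Section 4 we construct the approximate solution, invert its linearization, and prove the main results. The product estimates are proved in the appendix.

\section{The transformed problem}

Choose a length $\ell$, and measure stresses in units of $\jump{\rho}\gamma_a\ell$ and time in units of $2(\mu_1+\mu_2)/(\jump{\rho}\gamma_a\ell)$. In the new units $2(\mu_1+\mu_2)=1$, the gravity term in \eqref{NS} is $y\nu$, and the density is $R\rho$ with $\rho_2=1$. In terms of the original constants, $R$ and the new surface tension are
\begin{equation}\label{scaling}
R=\frac{\rho_2\jump{\rho}\gamma_a\ell^3}{4(\mu_1+\mu_2)^2},\qquad
\hat\sigma=\frac{\sigma}{\jump{\rho}\gamma_a\ell^2},\qquad
R^2\hat\sigma^3=\frac1{16\,\mathrm{Mo}} .
\end{equation}
If $\mathrm{Mo}$ is large, both can be made small by the choice of $\ell$. From now on we write $\sigma$ for $\hat\sigma$. It suffices to prove Theorem~\ref{th:main} for all sufficiently small $R>0$ and $\sigma\ge0$.

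Let $X=(x,y)+Y(t,x,y)$ be the position of the particle which was at $(x,y)$ at $t=-\infty$. In these coordinates $\rho$ and $\mu$ are constant on each side of $\{y=0\}$. Put
\[
F=\nabla X=(\partial_bX_a)_{ab},\qquad A=\cof F,\qquad G=\cof(F^\T F)=A^\T A .
\]
If $\det F=1$, then $G=(F^\T F)^{-1}$, $A=FG$ and $\nabla u+(\nabla u)^\T=A\,\partial_t(F^\T F)A^\T$. Hence the Piola stress is $SA=-\mu F\partial_tG-qA$. On the interface $\nu\,d\Gamma=A\ev\,dx$. Since the rows of $A$ are divergence free, \eqref{NS} becomes
\begin{equation}\label{lag}
\cN(Y,q)=\sigma\cK(Y),\qquad \jump{Y}=0,
\end{equation}
where, with $\mathsf g=(\nabla_xX)^\T\nabla_xX|_{y=0}$,
\[
\cN(Y,q)=\begin{pmatrix}
R\rho\,\partial_t^2Y+\mu\dv(F\partial_tG)+A\nabla q\\[1mm]
\det F-1\\[1mm]
\jump{\mu F\partial_tG}\ev+(\jump{q}-Y_\ev)A\ev
\end{pmatrix},\quad
\cK(Y)=\begin{pmatrix}0\\[1mm]0\\[1mm]
\dv_x\big(\sqrt{\det\mathsf g}\;\nabla_xX\,\mathsf g^{-1}\big)\end{pmatrix}.
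\]
The first two components are defined for $y\ne0$, and the third for $y=0$. The map $\cN$ is a polynomial and $\cN(0)=0$. Its derivative at zero is
\begin{equation}\label{L0}
L_0(Z,\pi)=\begin{pmatrix}
R\rho\,\partial_t^2Z-\mu\dv\partial_tT(Z)+\nabla\pi\\[1mm]
\dv Z\\[1mm]
-\jump{\mu\partial_tT(Z)}\ev+(\jump{\pi}-Z_\ev)\ev
\end{pmatrix},
\end{equation}
where $T(Z)=\nabla Z+(\nabla Z)^\T-2(\dv Z)I$.

We now introduce the function spaces. They depend on $R$ and on a number $\omega>0$. For $\xi\in\R^n\setminus\{0\}$ let $\lambda_\xi\in(0,1/|\xi|]$ be the linear growth rate without surface tension, which is defined in Lemma~\ref{le:symbol}. We call a pair $(\xi,\lambda)$ \emph{admissible} if $|\arg\lambda|\le\pi/4$ and
\begin{equation}\label{adm}
\re\lambda\ge
\begin{cases}\omega&\text{if }\lambda_\xi\ge 3\omega/2,\\
\max(2\omega,\omega^2|\xi|)&\text{if }\lambda_\xi<3\omega/2 .
\end{cases}
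\end{equation}
The jump in \eqref{adm} keeps $\lambda_\xi$ away from the boundary of the admissible set. In the first case $|\xi|\le1/\omega$. Hence every admissible pair satisfies
\begin{equation}\label{adm2}
\re\lambda\ge\max(\omega,\omega^2|\xi|).
\end{equation}
It follows that the sum of two admissible pairs is admissible if $\xi+\xi'\neq0$. Moreover,
\begin{equation}\label{adm3}
|\lambda+\lambda'|\ge\max(|\lambda|,|\lambda'|).
\end{equation}

An \emph{atom} is a function $f(y)e^{i(\xi|x)+\lambda t}$, $t<0$, with $(\xi,\lambda)$ admissible. We call $\xi$ its frequency, $\lambda$ its exponent and $f$ its profile. On profiles $\nabla$ acts as $(i\xi,\partial_y)$. Let $|f|_0$ be the norm in $L_1(\R\setminus\{0\})$, and put
\[
\Lambda=|\xi|^2+R|\lambda|,\qquad |f|_1=|\xi|\,|f|_0+|f'|_0,\qquad |f|_2=\Lambda|f|_0+|f''|_0 ,
\]
with derivatives taken on $\R\setminus\{0\}$. The elementary interpolation inequalities on a half-line give
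\begin{equation}\label{interp}
|f|_\infty\le|f|_1,\qquad \Lambda^{1/2}\big(|f|_\infty+|f'|_0\big)+|f'|_\infty\le C|f|_2 .
\end{equation}
Each of our spaces is determined by the \emph{size} that it assigns to an atom:
\begin{center}
\begin{tabular}{lll}
space&profile&size\\[1mm]
$\bA$&$f(y)$&$|f|_1$\\
$\bA_0$&constant $c$&$|c|$\\
$\EE_1$&$Y(y)$ with $\jump{Y}=0$&$|Y|_2+|\lambda|^{-1}|Y_\ev(0)|$\\
$\EE_2$&$q(y)$&$|\lambda|^{-1}|q|_1$\\
$\FF_1$&$f(y)$&$|\lambda|^{-1}|f|_0$\\
$\FF_2$&$\phi=\dv w$ with $\jump{w_\ev}=0$&$|\phi|_1+\Lambda|w|_0+|\lambda|^{-1}|w_\ev(0)|$\\
$\FF_3$&constant $g$&$|\lambda|^{-1}|g|$
\end{tabular}
\end{center}
In $\FF_2$ the choice of $w$ is part of the atom. The elements of each space are the measurable superpositions
\[
f=\int_{\R^n}\!\int f_{\xi,\lambda}(y)\,e^{i(\xi|x)+\lambda t}\,\varpi_\xi(d\lambda)\,d\xi,\qquad \varpi_\xi\ge0,
\]
whose \emph{density} $\varrho(\xi)=\int\mathrm{size}(f_{\xi,\lambda})\,\varpi_\xi(d\lambda)$ belongs to $L_1(\R^n)\cap L_2(\R^n)$. A function has many such representations, and we set
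\[
\|f\|=\inf\|\varrho\|_{L_1},\qquad \|f\|^{(2)}=\inf\|\varrho\|_{L_2},\qquad \tn{f}=\|f\|+\tau\|f\|^{(2)} .
\]
Two representations can be compared at each $\xi$ separately, so both infima can be approached simultaneously. An absolutely convergent series of representations is again a representation, so the spaces are complete under $\tn{\cdot}$.

The essential norm is $\|\cdot\|$. The second one only ensures decay in $x$, and its weight $\tau>0$ will be chosen last. We adjoin the constants to $\bA$ and $\bA_0$, and we put $\EE=\EE_1\times\EE_2$ and $\FF=\FF_1\times\FF_2\times\FF_3$.

\begin{prop}\label{pr:products}
The following maps are bounded for $\|\cdot\|$ and for $\tn{\cdot}$, with bounds that depend only on $n$.
\begin{itemize}
\item[(a)] The products $\bA\times\mathbb G\to\mathbb G$ for $\mathbb G\in\{\bA,\EE_2,\FF_1\}$, and $\bA_0\times\mathbb G\to\mathbb G$ for $\mathbb G\in\{\bA_0,\FF_3\}$.
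\item[(b)] $\nabla:\EE_1\to\bA$, \ $\partial_t:\bA\to\EE_2$, \ $\nabla:\EE_2\to\FF_1$, \ $R\partial_t^2:\EE_1\to\FF_1$, \ $\omega^2\nabla_x:\bA_0\to\FF_3$.
\item[(c)] The one-sided traces $\bA\to\bA_0$ and $\EE_2\to\FF_3$, and the map $Y\mapsto Y_\ev|_{y=0}$ from $\EE_1$ to $\FF_3$.
\item[(d)] The multilinear maps $\EE_1^r\to\FF_2$, $1\le r\le n+1$, of which the polynomial $Y\mapsto\det(I+\nabla Y)-1$ is composed.
\end{itemize}
In (a) and (d) the density of the result is at most a constant times the convolution of the densities of the factors. In particular, $\cN:\EE\to\FF$ is a polynomial whose coefficients are bounded independently of $R$, $\omega$ and $\tau$.
\end{prop}

The proof is given in the appendix.

\section{The Linearized Two-Phase Stokes Problem}

In this section $C$ and $c$ depend only on $n$, $\rho_1/\rho_2$ and $\mu_1/\mu_2$. We first omit gravity. For $\xi\ne0$, $\lambda\ne0$ and $|\arg\lambda|\le\pi/4$, consider the following problem for profiles:
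\begin{equation}\label{res}
\left\{\begin{aligned}
R\rho\lambda^2Z-\mu\lambda\dv T(Z)+\nabla\pi&=f,&\dv Z&=\phi,\\
-\lambda\jump{\mu T(Z)}\ev+\jump{\pi}\ev&=g,&\jump{Z}&=0.
\end{aligned}\right.
\end{equation}

\begin{lem}\label{le:res}
Let $\phi=\dv w$ with $\jump{w_\ev}=0$. Then \eqref{res} has a solution which depends linearly on the data and satisfies
\[
|Z|_2+|\lambda|^{-1}|\pi|_1\le C\big(|\lambda|^{-1}(|f|_0+|g|)+|\phi|_1+\Lambda|w|_0\big).
\]
For $(f,\phi,g)=(0,0,\ev)$ one has $\lambda Z_\ev(0)=|\xi|^{-1}\Phi(R\lambda/|\xi|^2)$, where
\begin{equation}\label{Phi}
\Phi(\zeta)=\int_0^\infty\frac{d\mathsf p(r)}{r+\zeta},\qquad\Phi(0)=1,
\end{equation}
with a fixed positive measure $\mathsf p$.
\end{lem}

\begin{proof}
(i) Rescale $y$ and the displacement so that $|\xi|=1$, and put $v=\lambda Z$, $\zeta=R\lambda/|\xi|^2$ and $s=(1+|\zeta|)^{1/2}$. All terms in the asserted estimate are invariant, and now $|v|_2=s^2|v|_0+|v''|_0$.

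The inverse of $\Delta=\partial_y^2-1$ on $\R$ is the convolution with $-\frac12e^{-|y|}$, and $\nabla^2\Delta^{-1}$ is bounded on $L_1(\R)$. The field $W=\nabla\Delta^{-1}\phi$ is continuous and has divergence $\phi$. It satisfies $|W|_0\le C|w|_0$ and $|W''|_0\le C|\phi|_1$. After subtracting $W$ from $Z$ we may assume $\phi=0$. We then have to solve
\begin{equation}\label{res2}
\rho\zeta v-\mu\dv T(v)+\nabla\pi=f,\quad\dv v=0,\quad -\jump{\mu T(v)}\ev+\jump{\pi}\ev=g,\quad\jump{v}=0,
\end{equation}
with $|v|_2+|\pi|_1\le C(|f|_0+|g|)$.
\smallskip\\
(ii) Let $f=0$ and $y>0$, and put $\alpha=(1+\rho\zeta/\mu)^{1/2}$. Then $|\alpha|$ and $\re\alpha$ are comparable to $s$. The decaying solution of the first two equations with $v(0)=a=(a_x,a_\ev)$ is given by
\begin{equation}\label{half}
v_\ev=a_\ev e^{-y}+b\,\psi(y),\qquad i(\xi|v_x)=-v_\ev',\qquad
\pi=\big(\rho\zeta a_\ev+\mu(\alpha+1)b\big)e^{-y},
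\end{equation}
where $b=a_\ev-i(\xi|a_x)$ and $\psi=(e^{-y}-e^{-\alpha y})/(\alpha-1)$, with $\psi=ye^{-y}$ if $\alpha=1$. The horizontal components orthogonal to $\xi$ are multiples of $e^{-\alpha y}$. Since $s^2(|\psi|_0+|\psi'|_0)+|\psi''|_0+|\psi'''|_0\le Cs$, we obtain
\begin{equation}\label{halfest}
|v|_2+|\pi|_1\le C\big(s|a|+s^2|a_\ev|\big).
\end{equation}
The case $y<0$ follows by reflection.
\smallskip\\
(iii) Let $f=0$ on both sides. By Korn's identity the form $\frac12\int\mu|T(v)|^2dy$ is coercive on the divergence free profiles in $H^1(\R)$. The Lax-Milgram lemma gives a solution of \eqref{res2}, and with $a=v(0)$ it satisfies
\[
s^2\|v\|_{L_2}^2+\|v'\|_{L_2}^2\le C|g||a|.
\]
As $|a|^2\le C\|v\|_{L_2}\|v'\|_{L_2}$, this yields $s|a|\le C|g|$. By \eqref{half}, the vertical component of the stress condition reads $(\rho_1+\rho_2)\zeta a_\ev=g_\ev+O(s|a|)$. Hence $s^2|a_\ev|\le C|g|$, and \eqref{halfest} gives the required estimate.
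\smallskip\\
(iv) For general $f$, restrict $f$ to one half-line and extend it by zero. Using the constants of that side, put
\[
\pi=\Delta^{-1}\dv f,\qquad v=(\rho\zeta-\mu\Delta)^{-1}(f-\nabla\pi)\quad\text{on }\R.
\]
Young's inequality gives $|v|_2+|\pi|_1\le C|f|_0$. Since $\dv v=0$, we also have $|v_\ev(0)|\le|v_\ev'|_0\le|v|_0$. Together with \eqref{interp} this shows
\[
s|v(0)|+s^2|v_\ev(0)|+|v'(0)|+|\pi(0)|\le C|f|_0 .
\]
Do this for both sides. The resulting jump of $v$ is removed by (ii), and the remaining jump of the stress by (iii).
\smallskip\\
(v) Let $\mathcal H$ be the closure of the divergence free $H^1$-profiles in $L_2(\R,\rho\,dy)$, and let $\mathsf S$ be the positive definite selfadjoint operator of the form in (iii). We have $|v_\ev(0)|^2\le C\|v_\ev\|_{L_2}\|v_\ev'\|_{L_2}\le C\|v\|_{\mathcal H}^2$. So $v_\ev(0)=(v|v_*)_{\mathcal H}$ for some $v_*\in\mathcal H$. For $g=\ev$ we get $v_\ev(0)=((\zeta+\mathsf S)^{-1}v_*|v_*)_{\mathcal H}$, which has the form \eqref{Phi} by the spectral theorem. For $\zeta=0$ the solution is \eqref{half} with $a=\ev$, because $2(\mu_1+\mu_2)=1$. Hence $\Phi(0)=1$.
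\end{proof}

The function $\Phi$ is the one denoted by $k$ in the boundary symbol of \cite{PS1,PS2}. Put
\[
m(\lambda)=\lambda|\xi|\big/\Phi(R\lambda/|\xi|^2).
\]

\begin{lem}\label{le:symbol}
The equation $m(\lambda)=1$ has exactly one positive root $\lambda_\xi$, and $\lambda_\xi\le1/|\xi|$. For $|\arg\lambda|\le\pi/4$ we have $|\lambda|/|m(\lambda)|\ge c|\xi|/\Lambda$. If in addition $|\lambda-\lambda_\xi|\ge\lambda_\xi/8$, then $|m(\lambda)-1|\ge c$.
\end{lem}

\begin{proof}
On the positive axis $\Phi$ decreases, and $c/(1+\zeta)\le\Phi(\zeta)\le1$. So $m(r)/r$ is nondecreasing and at least $|\xi|$. This proves the first assertion. It also shows that $r/\lambda_\xi$ lies between $1$ and $m(r)$.

Let $\lambda=re^{i\theta}$ with $0\le\theta\le\pi/4$; negative $\theta$ follow by conjugation. The integrand in \eqref{Phi} has its argument in $[-\theta,0]$. Its modulus is between $1$ and $1/\cos(\theta/2)$ times its value at $|\zeta|$. Therefore
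\[
\theta\le\arg m(\lambda)\le2\theta,\qquad \cos(\theta/2)\le|m(\lambda)|/m(r)\le1/\cos(\theta/2).
\]
The second assertion follows. If $m(\lambda)$ is close to $1$, then $\theta$ is close to $0$ and $m(r)$ is close to $1$. Hence $\lambda/\lambda_\xi$ is close to $1$, which proves the last assertion.
\end{proof}

\begin{thm}\label{th:flat}
For every $a\in\FF$, represented with density $\varrho$, there is $z\in\EE$ with $L_0z=a$ whose density is at most $C\varrho$. In particular, $z$ contains only frequencies that occur in $a$.
\end{thm}

\begin{proof}
It suffices to treat an atom $(f,\phi,g)$ of size one, with $\phi=\dv w$. The construction below is linear in the profile and measurable in $(\xi,\lambda)$.

Suppose first that $|\lambda-\lambda_\xi|\ge\lambda_\xi/8$. Let $(Z^0,\pi^0)$ solve \eqref{res}, and let $(Z^1,\pi^1)$ be the solution for the data $(0,0,\ev)$, so that $Z^1_\ev(0)=1/m(\lambda)$. Then
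\[
(Z,\pi)=(Z^0,\pi^0)+h\,(Z^1,\pi^1),\qquad h=\frac{m(\lambda)}{m(\lambda)-1}\,Z^0_\ev(0),
\]
satisfies $Z_\ev(0)=h$, and it therefore solves $L_0(Z,\pi)=(f,\phi,g)$. Since $\dv(Z^0-w)=0$, Lemmas~\ref{le:res} and~\ref{le:symbol} give
\[
|Z^0_\ev(0)|\le|w_\ev(0)|+|\xi|\,|Z^0-w|_0\le C\big(|\lambda|+|\xi|/\Lambda\big)\le C|\lambda|\big(1+|m(\lambda)|^{-1}\big).
\]
Hence $|h|\le C|\lambda|$. By Lemma~\ref{le:res}, the size of $(Z,\pi)$ is at most $C$.

Now suppose that $|\lambda-\lambda_\xi|<\lambda_\xi/8$. By \eqref{adm} this can only happen if $\lambda_\xi\ge3\omega/2$. Then all $\lambda'$ on the circle $|\lambda'-\lambda_\xi|=\lambda_\xi/4$ are admissible and comparable to $\lambda$. Cauchy's formula
\[
e^{\lambda t}=\frac1{2\pi i}\oint\frac{e^{\lambda't}}{\lambda'-\lambda}\,d\lambda'
\]
represents the given atom as a superposition, of bounded total size, of atoms covered by the first case.
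\end{proof}

\section{The nonlinear problem}

Fix $\Theta>0$. For an integer $N\ge\Theta$ and a number $K\ge4$ put
\[
\eps=\Theta/N,\qquad k_j=K^{j-1}\quad(1\le j\le N),\qquad\omega=1/(4k_N).
\]
From now on $C$ and the constants in $O(\cdot)$ may also depend on $\Theta$, but never on $N$, $K$, $R$, $\sigma$ or $\tau$. We write $o(1)$ for a quantity whose norm is at most $C_N(K^{-1}+R)$, where $C_N$ may in addition depend on $N$. We choose $N$ large first. Then we take $K$ so large and $R$ so small that all terms $o(1)$ below are bounded by $\eps^2$. Up to Proposition~\ref{pr:inverse}, all estimates refer to the norms $\|\cdot\|$.

The basic Stokes mode is
\[
U=e^{-|y|}\big(-y\cos x_1\,e_1+(1+|y|)\sin x_1\,\ev\big),\qquad \Pi=2\mu\sgn(y)\,e^{-|y|}\sin x_1 .
\]
One checks that $U\in C^1(\R^{n+1})$, $\dv U=0$, $\mu\Delta U=\nabla\Pi$ for $y\neq0$, and $\jump{\Pi}=U_\ev|_{y=0}$. Moreover,
\begin{equation}\label{skew}
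\nabla U|_{y=0}=\cos x_1\,J,\qquad J:=\ev\otimes e_1-e_1\otimes\ev .
\end{equation}
The entries of $\nabla U+(\nabla U)^\T$ are multiples of $ye^{-|y|}\sin x_1$ and $|y|e^{-|y|}\cos x_1$.

Let $\chi$ be a Schwartz function on $\R^n$ with $\chi(0)=1$ whose Fourier transform is even, nonnegative and supported in the unit ball. Define
\begin{equation}\label{seeds}
\begin{aligned}
(U_j,\pi_j)&=\frac{\eps}{k_j}\,e^{t/k_j}\chi(x/K)\,(U,\Pi)(k_jx,k_jy),\\
B_j&=\eps\,e^{t/k_j}\chi(x/K)\,(\nabla U)(k_jx,k_jy),\qquad D_j=B_j+B_j^\T .
\end{aligned}
\end{equation}
These functions have the exponent $1/k_j$ and frequencies within $1/K$ of $\pm k_je_1$. Such pairs are admissible, and
\begin{equation}\label{seedest}
\|(U_j,\pi_j)\|_\EE+\|B_j\|_\bA\le C\eps,\qquad
\|\nabla U_j-B_j\|_\bA+\|L_0(U_j,\pi_j)\|_\FF=o(1).
\end{equation}
Indeed, each term in $L_0(U_j,\pi_j)$ that does not cancel contains either the factor $R$ or a derivative of $\chi(x/K)$. For the second component $\phi$ one takes the horizontal field $w=-i\xi\phi/|\xi|^2$.

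Starting from $M_0=I$ and $z_0=0$, we define
\begin{equation}\label{approx}
M_j=M_{j-1}(I+B_j),\qquad z_j=(Y_j,q_j)=z_{j-1}+(M_{j-1}U_j,\pi_j).
\end{equation}
We put $F_j=I+\nabla Y_j$, $\bar D_j=D_1+\dots+D_j$ and $L_j=\cN'(z_j)$. The matrices $M_j$ are continuous across $y=0$, and the frequencies of $M_j$ and $z_j$ are at most $2k_j$. Our approximate solution is $z_N$.

By a \emph{coefficient of order $j$} we mean one of the finitely many polynomials in the entries of $M_j$ and $F_j$ which occur below. Apart from its constant term, a coefficient $c$ has frequencies at most $Ck_j$, and it has finitely many exponents, all in $[1/k_j,C]$. We always represent $c$ by its Fourier transform in $x$ for each of these exponents. If atoms are measured by the supremum of their profile, then $\nabla^rc$ has norm at most $C_Nk_j^r$ for $r=0,1,2$.

We call a function \emph{$j$-high} if all its frequencies are at least $Kk_j/8$. For $j$-high functions $Z\in\EE_1$ and $H\in\EE_2$ of norm one, the bounds just stated and \eqref{interp} give
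\begin{equation}\label{high}
\|(\nabla c)Z\|_\bA+\|(\nabla c)H\|_{\FF_1}+\|(c^\circ Z)|_{y=0}\|_{\FF_3}=o(1),
\end{equation}
where $c^\circ$ is $c$ without its constant term. In each of the three terms one gains the factor $k_j/|\xi|$. In the last term this is because $|Z(0)|\le C/|\xi|$, while the exponents of the product have modulus at least $1/k_j$.

The next lemma says that $F_j$ is close to a rotation.

\begin{lem}\label{le:strain}
For $1\le j\le N$ the following statements hold.
\begin{itemize}
\item[(a)] $\|M_j\|_\bA\le C$ and $\|F_j-M_j\|_\bA=o(1)$. Moreover, $\jump{q_j}-(Y_j)_\ev=o(1)$ in $\FF_3$.
\item[(b)] In $\bA$ we have $\det M_j=1+O(\eps)$ and $F_j^\T F_j=I+\bar D_j+O(\eps)$.
\item[(c)] $\bar D_j$ vanishes on $y=0$. On $j$-high functions, multiplication by $\bar D_j$ has norm at most $C\eps$ in $\bA$ and in $\FF_1$, and multiplication by $\partial_t\bar D_j$ has norm at most $C\eps$ from $\bA$ to $\EE_2$.
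\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{seedest} we have $\|M_j\|_\bA\le C(1+C_0\eps)^N\le C$, with $C_0$ independent of $\Theta$. The other two assertions follow from \eqref{seedest}, \eqref{high} and the identities
\begin{gather*}
F_j-M_j=\sum_{i\le j}\big(M_{i-1}(\nabla U_i-B_i)+(\nabla M_{i-1})U_i\big),\\
\jump{q_j}-(Y_j)_\ev=-\sum_{i\le j}\big((M_{i-1}-I)U_i\big)_\ev\quad\text{on }y=0 .
\end{gather*}
(b) Since $B_i$ has trace zero, $\det(I+B_i)=1+O(\eps^2)$. As $N\eps^2=\Theta\eps$, the first assertion follows. Next put $E_j'=M_j^\T M_j-I-\bar D_j$. Then
\[
E'_j=(I+B_j)^\T E'_{j-1}(I+B_j)+B_j^\T B_j+B_j^\T\bar D_{j-1}+\bar D_{j-1}B_j+B_j^\T\bar D_{j-1}B_j .
\]
The profiles of $D_i$ are $O(\eps k_i|y|)$ and their derivatives are $O(\eps k_i)$, whereas $B_j$ is concentrated in $|y|\lesssim1/k_j$. So for $i<j$ the products of $D_i$ and $B_j$ are $O(k_i/k_j)$ in $\bA$. Thus $\|E_j'\|\le(1+C\eps)\|E'_{j-1}\|+C\eps^2$, and $\|E_j'\|\le CN\eps^2\le C\eps$. Now use (a).
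\smallskip\\
(c) The profiles of $D_i$ are bounded by $C\eps k_i|y|e^{-k_i|y|}$, and
\[
\sup_y\sum_ik_i|y|e^{-k_i|y|}\le C .
\]
Hence for any profile $f$ the $L_1$-norms of its products with all atoms of $\bar D_j$ add up to at most $C\eps|f|_0$. This and \eqref{adm3} give the bound in $\FF_1$. In $\bA$ we apply the same argument to $|\xi|f$ and $f'$. The additional terms $D_i'f$ contribute at most $C\eps\sum_{i\le j}k_i|f|_0=o(1)|f|_1$. The assertion on $\partial_t\bar D_j$ follows in the same way, again by \eqref{adm3}.
\end{proof}

We let a matrix $M$ act on $\FF$ by $M(f,\phi,g)=(Mf,\phi,M|_{y=0}\,g)$. At high frequencies $L_j$ is a rotated copy of $L_0$.

\begin{lem}\label{le:conj}
Let $1\le j\le N$, and suppose that all frequencies of $(Z,\pi)\in\EE$ are at least $Kk_j/4$. Then
\[
\|(M_jZ,\pi)\|\le C\|(Z,\pi)\|,\qquad
\|L_j(M_jZ,\pi)-M_jL_0(Z,\pi)\|\le C\eps\|(Z,\pi)\| .
\]
For $j=0$ this holds trivially, without any condition on the frequencies.
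\end{lem}

\begin{proof}
We drop the index $j$ and assume $\|(Z,\pi)\|=1$. Multiplication by a coefficient keeps $Z$ and $\pi$ $j$-high, and it increases $\Lambda$ at most by a bounded factor. The first estimate follows from Leibniz' rule, Lemma~\ref{le:strain}(a) and \eqref{high}. For the second, let a dot denote the derivative at $z_j$ in the direction $(MZ,\pi)$, and put $E=F^\T F-I$.
\smallskip\\
(i) \emph{The viscous stress.} By \eqref{high} and Lemma~\ref{le:strain}(a) we have $\dot F=F\nabla Z+o(1)$ in $\bA$. Hence
\[
\dot E=(\nabla Z)^\T(I+E)+(I+E)\nabla Z+o(1).
\]
By Lemma~\ref{le:strain}(b),(c), $E$ is bounded in $\bA$ and acts on $j$-high functions with norm $O(\eps)$. The same is therefore true of every polynomial in $E$ without constant term. Since $G=\cof(I+E)$, we get
\[
\dot G=-T(Z)+O(\eps)\ \text{ in }\bA,\qquad \dot F\,\partial_tG=O(\eps)\ \text{ in }\EE_2 .
\]
Consequently,
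\[
(F\partial_tG)^{\textstyle\cdot}=-M\partial_tT(Z)+O(\eps)\quad\text{in }\EE_2 .
\]
By \eqref{high}, its divergence equals $-M\dv\partial_tT(Z)+O(\eps)$ in $\FF_1$. Its traces are controlled in $\FF_3$ by Proposition~\ref{pr:products}(c).
\smallskip\\
(ii) \emph{The pressure.} The identity $(\det F)A=FG$ shows that $A-M$ acts on $j$-high functions with norm $O(\eps)$. It also shows that $A-M=O(\eps)$ in $\bA_0$ on $y=0$. Thus $A\nabla\pi=M\nabla\pi+O(\eps)$ in $\FF_1$.

Next, $\dot A$ is $j$-high and bounded in $\bA$. So its profiles have total $L_1$-norm at most $C/(Kk_j)$. The profiles of $\nabla\pi_i$ are bounded by $C\eps$, and their exponent is $1/k_i$. It follows that $\|\dot A\nabla q_j\|_{\FF_1}\le C\eps\sum_{i\le j}k_i/(Kk_j)=o(1)$.

On the interface, \eqref{high} and Lemma~\ref{le:strain}(a) give
\[
\big(\jump{\pi}-(MZ)_\ev\big)A\ev+\big(\jump{q_j}-(Y_j)_\ev\big)\dot A\ev=\big(\jump{\pi}-Z_\ev\big)M\ev+O(\eps)\quad\text{in }\FF_3 .
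\]
(iii) \emph{Inertia.} We have
\[
R\rho\,\partial_t^2(MZ)-R\rho M\partial_t^2Z=R\rho\,\big(2\partial_tM\,\partial_tZ+(\partial_t^2M)Z\big).
\]
The exponents of $M$ are bounded and the frequencies of $Z$ are at least one. So this is $O(R)$ in $\FF_1$.
\smallskip\\
(iv) \emph{The determinant.} We have $(\det F)^{\textstyle\cdot}=\dv Z+\dv w$, where $w=cZ$ and
\[
c=A^\T M-I=(\det F-1)I+A^\T(M-F).
\]
This coefficient has no constant term, and it is $O(\eps)$ in $\bA$ by Lemma~\ref{le:strain}. Its last row is continuous across $y=0$, since $A\ev$ contains only horizontal derivatives. Hence $\jump{w_\ev}=0$, atom by atom. The first two terms in the $\FF_2$-size of $\dv w$ are $O(\eps)$, by Leibniz' rule and \eqref{high}. The third term is $o(1)$ by \eqref{high}.

Adding (i)--(iv) and comparing with \eqref{L0} proves the lemma.
\end{proof}

\begin{prop}\label{pr:residual}
We have $\|z_j-z_{j-1}\|\le C\eps$ and $\|z_j\|\le C$ for all $j$, and $\|\cN(z_N)\|\le C\eps$.
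\end{prop}

\begin{proof}
The first two bounds follow from \eqref{seedest} and Lemma~\ref{le:conj}. Taylor's formula, Lemma~\ref{le:conj} and \eqref{seedest} now give
\[
\cN(z_j)-\cN(z_{j-1})=L_{j-1}(M_{j-1}U_j,\pi_j)+O(\eps^2)=M_{j-1}L_0(U_j,\pi_j)+O(\eps^2)=O(\eps^2).
\]
Sum over $j$ and use $N\eps^2=\Theta\eps$.
\end{proof}

The norm of $z_N$ is not small, so $L_N$ is not a small perturbation of $L_0$. Nevertheless it is onto, with a bound that does not depend on $N$.

\begin{prop}\label{pr:inverse}
Let $N$ be large, let $K$ and $R$ be as above, and let $\tau$ be sufficiently small. Then for every $a\in\FF$ there is $z\in\EE$ with $L_Nz=a$ and $\tn{z}\le C\tn{a}$.
\end{prop}

\begin{proof}
(i) Divide the frequency space into $N$ bands by the spheres $|\xi|=k_l/2$, $2\le l\le N$, and number the bands from the inside. Let $a_l$ be the part of $a$ in the $l$-th band, so that $\|a\|=\sum_l\|a_l\|$.

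Fix $l$ and put $M=M_{l-1}$. By Theorem~\ref{th:flat} we can solve
\[
L_0(Z,\pi)=(\cof M)^\T a_l,\qquad\|(Z,\pi)\|\le C\|a_l\| .
\]
If $l\ge2$, the frequencies of $(Z,\pi)$ are at least $k_l/2-Ck_{l-1}\ge Kk_{l-1}/4$. Put $z^l=(MZ,\pi)$. We have $M(\cof M)^\T=(\det M)I$, so Lemmas~\ref{le:strain}(b) and~\ref{le:conj} give
\begin{equation}\label{step1}
\|z^l\|\le C\|a_l\|,\qquad\|L_{l-1}z^l-a_l\|\le C\eps\|a_l\| .
\end{equation}
If $l<N$, the frequencies of $z^l$ are at most $k_{l+1}$.
\smallskip\\
(ii) Write $L_N=L_{l-1}+\sum_{i=l}^N(L_i-L_{i-1})$. By Proposition~\ref{pr:residual} each difference has norm at most $C\eps$, and
\[
(L_i-L_{i-1})z^l=r_i+O(\eps^2\|a_l\|),\qquad r_i:=\cN''(z_{i-1})[z_i-z_{i-1},z^l].
\]
Let $i\ge l+2$. The frequencies of $z_i-z_{i-1}$ lie within $Ck_{i-1}$ of $\pm k_ie_1$, while those of $z_{i-1}$ and $z^l$ are at most $2k_{i-1}$. Since $\cN$ has bounded degree, all frequencies of $r_i$ are at least $k_i/2$. Together with \eqref{step1} we obtain
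\begin{equation}\label{step2}
L_Nz^l=a_l+r+\sum_{i\ge l+2}r_i,\qquad\|r\|,\ \|r_i\|\le C_1\eps\|a_l\|,
\end{equation}
where $r_i$ belongs to the bands with index at least $i$. The constant $C_1$ does not depend on $N$.
\smallskip\\
(iii) Let $\beta=4C_1$ and $\|a\|_*=\sum_le^{-\beta\eps l}\|a_l\|$. Then $e^{-\beta\Theta}\|a\|\le\|a\|_*\le\|a\|$. By \eqref{step2},
\[
\|L_Nz^l-a_l\|_*\le C_1\eps\Big(e^{\beta\Theta}+\sum_{i\ge1}e^{-\beta\eps i}\Big)\|a_l\|_*
\le\Big(C_1\eps\,e^{\beta\Theta}+\frac14\Big)\|a_l\|_* .
\]
For large $N$ the last factor is at most $1/2$. Thus $\tilde z=\sum_lz^l$ satisfies
\begin{equation}\label{step3}
\|\tilde z\|\le C\|a\|,\qquad\|L_N\tilde z-a\|_*\le\tfrac12\|a\|_* .
\end{equation}
(iv) We turn to the second norm. In (i) we may solve separately for $a_l$ and for $((\cof M)^\T-I)a_l$. Then $\tilde z=z'+z''$, where $L_0z'=a$ and the density of $z'$ is at most $C$ times that of $a$. Every term of $z''$ arises through at least one multiplication by a coefficient without constant term. Every term of $(L_N-L_0)z'$ contains a factor $z_N$. All these factors have densities in $L_1\cap L_2$. Young's inequality therefore gives
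\[
\|\tilde z\|^{(2)}\le C\|a\|^{(2)}+C'\|a\|,\qquad\|L_N\tilde z-a\|^{(2)}\le C'\|a\|,
\]
with some $C'$ that may depend on $N$ and $K$.

Let $\tau C'e^{\beta\Theta}\le1/4$. Then $\tn{\tilde z}\le C\tn{a}$. By \eqref{step3}, passing from $a$ to $a-L_N\tilde z$ reduces the norm $\|\cdot\|_*+\tau\|\cdot\|^{(2)}$ by the factor $3/4$. This norm is equivalent to $\tn{\cdot}$, with constant $e^{\beta\Theta}$. Iterating and summing the resulting series proves the proposition.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{th:main}.}
(i) \emph{Existence.} By Lemma~\ref{le:strain}, the metric $\mathsf g$ of $Y_N$ is $I+O(\eps)$ in $\bA_0$. We choose $\tau$ so small that this estimate and those of Proposition~\ref{pr:residual} also hold for $\tn{\cdot}$.

For small $\eps$, the power series of $\sqrt{\det\mathsf g}\,\mathsf g^{-1}$ converges in $\bA_0$ on a ball around $Y_N$ whose radius does not depend on $N$. By Proposition~\ref{pr:products}(b), $\cK$ and its derivative are bounded on this ball by $C\omega^{-2}$. Let $\sigma\le\eps\omega^2$ and put $\mathcal G=\cN-\sigma\cK$. Then
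\[
\tn{\mathcal G(z_N)}\le C\eps,\qquad\tn{\mathcal G'(z)-L_N}\le C\big(\eps+\tn{z-z_N}\big).
\]
We use the iteration of Graves \cite{Gr}. Start with $z^{(0)}=z_N$, and choose $z^{(i+1)}$ by Proposition~\ref{pr:inverse} so that
\[
L_N\big(z^{(i+1)}-z^{(i)}\big)=-\mathcal G(z^{(i)}),\qquad \tn{z^{(i+1)}-z^{(i)}}\le C\tn{\mathcal G(z^{(i)})}.
\]
Our spaces are invariant under complex conjugation, so all iterates can be taken real. For small $\eps$, induction gives $\tn{\mathcal G(z^{(i)})}\le2^{-i}\tn{\mathcal G(z_N)}$ and $\tn{z^{(i)}-z_N}\le C\eps$. The limit $z=(Y,q)\in\EE$ solves \eqref{lag}. By Lemma~\ref{le:strain}(a) and \eqref{interp},
\begin{equation}\label{close}
\sup_{t<0}\|\nabla X(t)-M_N(t)\|_\infty\le C\eps .
\end{equation}
(ii) \emph{Regularity in the particle labels.} All parameters are now fixed. Since $\Lambda\ge R\omega$, the $\EE_1$-size of a profile controls its norm in $W^1_1\cap W^1_\infty$. By \eqref{adm2}, both $|\xi|$ and $|\lambda|$ are bounded by a multiple of $\re\lambda\ge\omega$. Hence $Y$ is real analytic in $(t,x)$ for $t<0$. By Plancherel's theorem, for every $t_0<0$ and every derivative $\partial$ of any order in $(t,x)$,
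\begin{equation}\label{decay}
\|\partial Y(t)\|_{W^1_2\cap W^1_\infty(\R^{n+1})}+\|\partial Y(t,\cdot,0)\|_{L_2\cap L_\infty(\R^n)}\le C_{\partial,t_0}\,e^{\omega t},\qquad t\le t_0 .
\end{equation}
The interface norms of $\partial\jump{q}$ obey the same bound. Moreover, $F$ is continuous on each closed half-space.
\smallskip\\
(iii) \emph{The flow map.} The two traces of $F$ on $y=0$ differ only in the last column. So all their convex combinations have determinant one. By the inverse function theorem for Lipschitz maps \cite{Cl}, $X(t,\cdot)$ is a local homeomorphism. It is proper because $Y$ is bounded. It is therefore a covering map, and hence a homeomorphism of $\R^{n+1}$. Its inverse is Lipschitz, since $F^{-1}=A^\T$ is bounded. Thus $\Gamma(t)=X(t,\R^n\times\{0\})$ is an embedded analytic hypersurface.
\smallskip\\
(iv) \emph{The Eulerian solution.} Put $u=\partial_tX\circ X^{-1}$, and transport $q$ in the same way. Then $u$ is Lipschitz and divergence free, and $V=(u|\nu)$. At each time, $(u,q)$ is a weak solution of the stationary two-phase Stokes problem with force $-R\rho\,\partial_t^2X\circ X^{-1}$ and stress jump $(\sigma\kappa+y)\nu$. The force is Lipschitz on each side, and the stress jump is smooth.

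This transmission problem is elliptic in the sense of \cite{ADN}. The local Schauder estimates show that $(u,q)$ is of class $C^2\times C^1$ up to the interface from either side. Summing the local $L_p$-estimates and using \eqref{decay}, we obtain
\[
\|u(t)\|_{W^2_p(\Omega(t))}+\|\nabla q(t)\|_{L_p(\Omega(t))}\le C_{p,t_0}\,e^{\omega t},\qquad t\le t_0,\quad 2\le p<\infty .
\]
Since $\partial_tu+(u|\nabla)u=\partial_t^2X\circ X^{-1}$, we have a classical solution of \eqref{NS}, and (a) holds. For very negative $t$ the horizontal part of $X(t,\cdot,0)$ is a diffeomorphism of $\R^n$ close to the identity. Now (b) follows from \eqref{decay}.
\smallskip\\
(v) \emph{The rotation.} By \eqref{skew} and \eqref{seeds}, on $y=0$ the matrix $M_N$ is a product of $N$ factors $I+a_jJ=\exp(a_jJ)+O(\eps^2)$ with $|a_j|\le\eps$. With \eqref{close} this gives, for both traces,
\[
\nabla X(t,x,0)=\exp\big(\theta(t,x)J\big)+O(\eps),\qquad
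\theta(t,x)=\eps\,\chi(x/K)\sum_{j=1}^Ne^{t/k_j}\cos(k_jx_1).
\]
Let $P(t)=X(t,0,0)$ and $\vartheta(t)=\theta(t,0)$. Then $\vartheta$ increases from $0$ to $N\eps=\Theta$, and
\[
\nu(t,P(t))=A\ev/|A\ev|=\cos\vartheta(t)\,\ev-\sin\vartheta(t)\,e_1+O(\eps).
\]
This proves (c) if $N$ is large. The only conditions imposed on the scaled parameters were that $R$ be small in terms of $N$, and that $\sigma\le\eps\omega^2$. By \eqref{scaling} the theorem follows, and so does Remark~\ref{rem:main}(a).
\hfill$\square$
\medskip

\noindent{\bf Proof of Corollary~\ref{cor:main}.}
Apply Theorem~\ref{th:main} with $\Theta=2\pi$ and $\delta=1/2$. For very negative $t$ we have $\nu_\ev>0$ everywhere. When $\vartheta(t)=\pi$ we have $\nu_\ev<0$ at $P(t)$. By \eqref{decay}, $\nu\to\ev$ at spatial infinity, locally uniformly in time. Hence there is a first time $t_1<0$ at which $\nu_\ev$ vanishes somewhere.

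For $t<t_1$ the vertical projection $\Gamma(t)\to\R^n$ is a proper local diffeomorphism. So $\Gamma(t)$ is the graph of a function $h$, analytic in $(t,x)$, and $\|\nabla h(t)\|_\infty\to\infty$ as $t\to t_1$. When $\vartheta(t)=\pi$, the Jacobian of the projection takes both signs. Then the projection is not injective, and $\Gamma(t)$ is not a graph.

Finally take $(u_0,h_0)=(u(t_0),h(t_0))$ with $t_0$ very negative, and shift time so that $t_*=t_1-t_0$. These data are arbitrarily small by Theorem~\ref{th:main}(b). They are compatible because they come from a classical solution. By steps (ii) and (iv) above, our solution belongs to the uniqueness class of \cite{PS1} for times near $t_0$. It therefore extends the local solution constructed there.
\hfill$\square$

\section{Appendix}

\noindent{\bf Proof of Proposition~\ref{pr:products}.}
Frequencies and exponents add under multiplication, and a sum of admissible pairs is admissible outside a null set. It therefore suffices to estimate sizes of atoms. The statement on densities then follows by integration, and the bounds for $\|\cdot\|$ and $\tn{\cdot}$ follow from Young's inequality.
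\smallskip\\
(a) For two profiles with frequencies $\xi$ and $\xi'$, \eqref{interp} gives
\[
|fg|_0\le|f|_1|g|_0,\qquad |fg|_1\le|f|_1|g|_\infty+|f|_\infty|g|_1\le2|f|_1|g|_1,
\]
where $|fg|_1$ is taken at the frequency $\xi+\xi'$. The weights $|\lambda|^{-1}$ do not increase under multiplication, by \eqref{adm3}.
\smallskip\\
(b), (c) These follow directly from the definition of the sizes and from \eqref{interp}. For the last map in (b) use $\omega^2|\xi|\le|\lambda|$, which is part of \eqref{adm2}.
\smallskip\\
(d) Write $x_{n+1}=y$. The polynomial $\det(I+\nabla Y)-1$ is the sum of the principal minors of $\nabla Y$. So we have to estimate
\[
\phi=\frac{\partial(Y^1_{a_1},\dots,Y^r_{a_r})}{\partial(x_{a_1},\dots,x_{a_r})},\qquad 1\le a_1<\dots<a_r\le n+1,
\]
for atoms $Y^i$ of size one in $\EE_1$, with parameters $\xi_i,\lambda_i,\Lambda_i$. By (a) and (b), $|\phi|_1\le C$.

Choose $i$ such that $\Lambda_i$ is maximal. Then the parameter $\Lambda$ of $\phi$ is at most $r^2\Lambda_i$. Expanding along the $i$-th row we write $\phi=\dv w$, where each component of $w$ is either zero or $Y^i_{a_i}$ times a cofactor. By \eqref{interp}, $\Lambda|w|_0\le C\Lambda_i|Y^i|_0\le C$.

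The component $w_\ev$ vanishes unless $a_r=n+1$. In that case it equals $\pm Y^i_{a_i}$ times a Jacobian of the other factors with respect to horizontal variables only. Hence $\jump{w_\ev}=0$. If $i=r$, then $|w_\ev(0)|\le C|Y^r_\ev(0)|\le C|\lambda_r|$. If $i\ne r$, then \eqref{interp} and $|\xi_r|^2\le\Lambda_i$ give
\[
|w_\ev(0)|\le C\,|Y^i(0)|\,|\xi_r|\,|Y^r_\ev(0)|\le C\Lambda_i^{-1/2}|\xi_r|\,|\lambda_r|\le C|\lambda_r| .
\]
By \eqref{adm3}, $|\lambda_r|\le|\lambda_1+\dots+\lambda_r|$. So $\phi$ has size at most $C$ in $\FF_2$.

Finally, every term of $\cN$ is a composition of the maps in (a)--(d), up to the piecewise constant factors $\rho$ and $\mu$.
\hfill$\square$

\end{document}
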